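# Logarithmic conformal structures on projective manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify projective manifolds of dimension at least three with a normal crossing boundary and a logarithmic conformal structure. Flatness is not assumed.

## Introduction

A holomorphic conformal structure is called *flat* if it is locally isomorphic to that of the hyperquadric $Q_n$. Kobayashi and Ochiai classified conformal structures on compact surfaces and on Kähler–Einstein manifolds [KO]. Ye treated projective manifolds whose canonical bundle is not nef [Ye], and Jahnke and Radloff treated projective threefolds [JR1]. In dimension $n\ge3$ the main theorem of [JR2] reads as follows.

**Theorem** (Jahnke–Radloff). *A projective manifold with a flat holomorphic conformal structure is $Q_n$, a finite étale quotient of an abelian variety, or a quotient of the Lie ball.*

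We drop flatness and allow a boundary. Let $X$ be a projective manifold and $D$ a reduced simple normal crossing (snc) divisor. A *logarithmic conformal structure* is an everywhere nondegenerate section
$$g\in H^0(X,S^2\Omega^1_X(\log D)\otimes L),\qquad L\in \mathrm{Pic}(X).$$
Put $U=X\setminus D$ and $\kappa=\kappa(K_X+D)$. Three open subsets of $Q_n$ will occur:
$$\mathbb D_0=\mathbb C^n,\qquad \mathbb D_1=\mathbb H\times\mathbb C^{n-1},\qquad \mathbb D_n=\text{the Lie ball}.$$

**Theorem A.** *Let $(X,D)$ carry a logarithmic conformal structure, $n\ge3$. Then $\kappa\in\{-\infty,0,1,n\}$. If $\kappa\geq0$, then $g$ is flat, and $U$ is conformally the complement of an algebraic subset of codimension at least two in a quotient $\Gamma\backslash\mathbb D_\kappa$. If $K_X+D$ is nef, then $U=\Gamma\backslash\mathbb D_\kappa$. Moreover:*

1. *for $\kappa=0$, the quotient is finitely covered by a principal $(\mathbb C^*)^k$-bundle over an abelian variety;*
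2. *for $\kappa=1$, it fibers over a hyperbolic orbifold curve, and the fibers are finite quotients of $\mathbb C^*$-bundles over abelian varieties with period matrix $\tau\cdot I_{n-2}$;*
3. *for $\kappa=n$, the group $\Gamma$ is a lattice.*

All three cases occur in every dimension. The second has no compact counterpart.

**Theorem B.** *If $\kappa=-\infty$, the minimal model program transforms $(X,D)$ into a pair $(X',D')$ with quotient singularities on which $g$ is again a logarithmic conformal structure. One of the following holds.*

1. *$D'=0$ and $X'$ is a finite quotient of $Q_n$.*
2. *There is a fibration $X'\to Y$ which, locally over $Y$, is a finite quotient of the product of a polydisc with $\mathbb P(w_1,\dots,w_r,\delta_1,\dots,\delta_h)$, where $r\ge n/2$ and $h\geq1$. The boundary consists of the last $h$ coordinate hyperplanes and of coordinate hyperplanes of the polydisc. The coefficients of $g$ are weighted homogeneous polynomials along the fibers.*

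Non-flat structures do occur in the second case. There we obtain a normal form over the base; we do not list the possible bases. For $D=0$ the theorems give the list of Jahnke and Radloff without the flatness hypothesis.

The closest earlier work is by Corrêa and Massarenti [CM]. They study one extremal ray when $K_X+D$ is not nef, and they treat $K_X+D\equiv0$ under additional Bochner, holonomy and monodromy hypotheses. We do not use their results. Examples 1.2 and 1.3 show that their extra hypotheses cannot simply be omitted, and that birational contractions must be added to their list.

We use the following recent theorem ([OA]; see also [HJL]): *a projective log canonical pair with pseudoeffective log canonical divisor has a good minimal model.* It enters only in Section 7. The cases where $K_X+D$ is semiample or not pseudoeffective do not depend on it.

**Notation.** Write $T=T_X(-\log D)$ and $\Omega=T^*$. Then $g$ gives $T\simeq\Omega\otimes L$, so $nL\sim-2(K_X+D)$. We write $v^\flat=g(v,\cdot)$, and $\sharp$ for the inverse map. Throughout, $n\ge3$.

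## 1. The hyperquadric and its open subsets

### Development

The complement of a tangent hyperplane section in $Q_n$ is $\mathbb C^n$. Its conformal structure is given by
$$g_0=2\,d\tau\,dw-q(dz,dz),\qquad(\tau,z,w)\in\mathbb C\times\mathbb C^{n-2}\times\mathbb C,$$
with $q$ nondegenerate. We put $\mathbb D_1=\{\operatorname{Im}\tau>0\}$. Its complement in $Q_n$ is the closure of $\{\operatorname{Im}\tau<0\}$, and $\mathbb D_n$ is a bounded convex domain. So each of them is the interior of its closure.

By Liouville's theorem, local conformal maps of $Q_n$ extend globally. Hence a flat structure has an étale developing map from the universal cover to $Q_n$.

### Examples

**1.1. Example.** Let $q$ be even, integral and positive definite. The maps
$$(\tau,z,w)\mapsto\big(\tau,\ z+a\tau+b,\ w+q(a,z)+\tfrac12q(a,a)\tau+c\big)\tag{1}$$
with $a,b,c$ integral preserve $g_0$. The usual action of $SL_2(\mathbb Z)$ in the theory of Jacobi forms is conformal. Dividing $\mathbb D_1$ by these maps and a congruence subgroup gives a theta bundle, without its zero section, over a fiber power of a universal elliptic curve.

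On a smooth projective toroidal compactification [Pi], the logarithms of the toric coordinates are linear in $(\tau,z,w)$. So $g_0$ extends to a logarithmic conformal structure, and $\kappa=1$. The same reasoning applies to toroidal compactifications of neat arithmetic quotients of $\mathbb D_n$.

**1.2. Example.** Semiabelian varieties give $\kappa=0$, but there are other examples. Divide $\mathbb C^3\times\mathbb C^3$ by
$$(z,w)\mapsto(z+\gamma,\ w+\bar\gamma\times z+\tfrac12\bar\gamma\times\gamma+c),\qquad\gamma\in\mathbb Z[i]^3,\ c\in\mathbb Z^3.$$
The metric $\sum dz_j\,dw_j$ is invariant. The quotient is a $(\mathbb C^*)^3$-bundle over an abelian threefold, and its fundamental group is not virtually abelian.

**1.3. Example.** Blow up a point of $U$ and add the exceptional divisor $E$ to $D$. The new bundle $\Omega$ is the pullback of the old one twisted by $\mathcal O(E)$ (compare [Dr]), so $g$ lifts. Thus the subset removed in Theorem A can be nonempty. An abelian threefold gives in this way a non-nef pair missing from the first theorem of [CM].

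**1.4. Example.** Let $A$ be an abelian variety of dimension $m\ge3$ with linear coordinates $x_j$. On $A\times\mathbb C^m\subset A\times\mathbb P^m$, the metric
$$\textstyle\sum dx_j\,dy_j+y_1\,dx_2^2+y_2\,dx_3^2$$
is a logarithmic conformal structure. It is the Riemann extension [PW] of a connection which is Ricci flat but not flat. Hence it is not conformally flat.

## 2. Logarithmic conformal structures

### Orbifold pairs

An *orbifold pair* is a projective dlt pair $(X,D)$, with $D$ reduced, which is locally analytically the quotient of an snc pair by a finite group acting freely in codimension one. Bundles, coverings and fundamental groups are taken in the orbifold sense, and local computations are made in charts.

The isotropy groups act faithfully on $T$. Indeed, an element acting trivially on $T_p$ fixes the stratum through $p$ pointwise, and a dlt pair is snc at the general point of every stratum.

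We use the following classical facts about a conformal structure without boundary ([ČS], [Le]). There is a bundle $\mathcal A$, the adjoint tractor bundle, with a holomorphic connection and a surjection onto the tangent bundle. This connection is flat exactly when $g$ is flat. Conformal vector fields are the parallel sections of a second holomorphic connection on $\mathcal A$. Null geodesics carry canonical projective structures.

### The Levi-Civita connection

A section $s\in H^0(X,L^{-N})$ defines a metric $g_s=s^{1/N}g$ on $\{s\neq0\}$, up to roots of unity. Its Levi-Civita connection $\nabla^s$ is a single-valued logarithmic connection on $T$. For two sections, with $\Upsilon=\frac1{2N}d\log(s'/s)$,
$$\nabla^{s'}_\xi\eta-\nabla^s_\xi\eta=\Upsilon(\xi)\eta+\Upsilon(\eta)\xi-g(\xi,\eta)\Upsilon^\sharp.\tag{2}$$

Global logarithmic forms on projective snc pairs are closed [De]. Passing to a cyclic cover gives Bogomolov's observation:

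$(*)$ *If $\alpha$ is an $L$-valued logarithmic one-form on a projective pair mapping to $X$, then $s^{1/N}\alpha$ is closed.*

**2.1. Proposition.** *The connection $\nabla^s$ has no poles on $\{s\ne0\}$.*

*Proof.* Let $D_i=\{z=0\}$ be a component of $D$, and put $e=z\partial_z$. The restriction of $e$ to $D_i$ is a global section of $T|_{D_i}$. The pullback of $\Omega|_{D_i}$ to the compactified normal bundle of $D_i$ is the logarithmic cotangent bundle of that space. So $(*)$ applies to $e^\flat$, and $d(g_s(e,\cdot))$ vanishes along $D_i$ as a logarithmic form.

For $\xi,\eta$ in the commuting coordinate frame of $T$, the Koszul formula reads
$$2g_s(\nabla^s_e\xi,\eta)=e\big(g_s(\xi,\eta)\big)+d\big(g_s(e,\cdot)\big)(\xi,\eta).$$
Both terms vanish on $D_i$, so the residue is zero. ∎

**2.2. Corollary.** *If $K_X+D$ is semiample, then $2\,\mathrm{ch}_2(T)=\frac{n-2}4c_1(L)^2$.*

*Proof.* The sets $\{s\neq0\}$ cover $X$. By Proposition 2.1, the Atiyah class of $T$ is represented by the right side $a(\Upsilon)$ of (2). Direct calculation gives $\operatorname{tr}(a(\Upsilon)\wedge a(\Upsilon'))=(n-2)\,\Upsilon\wedge\Upsilon'$. The cocycle $\Upsilon$ represents half the Atiyah class of $L$, up to sign. ∎

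## 3. Toric bundles

**3.1. Lemma.** *Let $(X,D)$ be an orbifold pair of any dimension with $K_X+D\sim_{\mathbb Q}0$ and $\mathrm{ch}_2(T)\equiv0$. Then a finite étale cover is a smooth toric bundle, with its toric boundary, associated with a principal $(\mathbb C^*)^k$-bundle over an abelian variety.*

*Proof.* By generic semipositivity [CP], $T$ is semistable for every polarization. On a projective klt variety, a semistable reflexive sheaf with vanishing first and second orbifold Chern classes becomes locally free on a finite quasi-étale cover [LT]. Since isotropy acts faithfully on $T$, that cover is a manifold. There $T$ is numerically flat [Si3].

By [DL, Corollary 1.7], a projective snc pair with numerically flat $T$ is a locally trivial toric bundle over an étale quotient of an abelian variety. A further étale cover reduces the structure group to the torus. ∎

**3.2. Lemma.** *Consider the bundle on $\mathbb C^d/\Lambda$ defined by a representation $\gamma\mapsto\exp N_\gamma$, where the $N_\gamma$ are commuting nilpotent matrices depending antilinearly on $\gamma\in\mathbb C^d$. Its holomorphic sections are the constant vectors killed by all $N_\gamma$.*

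*Proof.* Write $N_z=\sum\bar z_jN_j$. For a section $\sigma$, the function $u=\exp(-N_z)\sigma(z)$ is periodic and satisfies $\partial u/\partial\bar z_j=-N_ju$. As the $N_j$ are nilpotent, all nonconstant Fourier modes of $u$ vanish. Then $N_ju=0$ and $\sigma=u$. ∎

**3.3. Proposition.** *Let $(X,D)$ be an orbifold pair with a logarithmic conformal structure and $K_X+D\sim_{\mathbb Q}0$. Then the universal cover of $U$ is conformally $\mathbb D_0$, and $U$ is as in Theorem A(1).*

*Proof.* After an étale cover, $L$ is trivial. By Corollary 2.2 and Lemma 3.1, we may assume that $U$ is a principal torus bundle over $\mathbb C^d/\Lambda$. By the Appell–Humbert theorem, the deck transformations of $\mathbb C^d\times\mathbb C^k$ have the form
$$(z,w)\mapsto(z+\gamma,\ w+H(z,\gamma)+\text{const}),$$
with $H$ linear in $z$ and antilinear in $\gamma$. So $S^2\Omega$ is the pullback of a bundle as in Lemma 3.2, and $g$ has constant coefficients. ∎

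## 4. Extremal contractions

**4.1. Theorem.** *Let $(X,D)$ be an orbifold pair with a logarithmic conformal structure. Let $\varphi:X\to Y$ contract a $(K_X+D)$-negative extremal ray. If $\varphi$ is birational, the resulting divisorial contraction or flip $(X^+,D^+)$ is again such a pair. Otherwise $(X,D)$ is as in (1) or (2) of Theorem B.*

Fix a fiber $\Phi=\varphi^{-1}(y)$ of positive dimension, and let $D_1,\dots,D_k$ be the components of $D$ meeting it. Replace $Y$ by a small affine neighborhood of $y$. Then $L$ is $\varphi$-ample and $D_i\sim_{\mathbb Q}\delta_iL$ for some $\delta_i\in\mathbb Q$.

### Rational curves

Here we follow the use of null geodesics in [Ye] and of positive normal bundles in [BM].

**4.2. Lemma.** *Let $M$ be a connected orbifold with a conformal structure and no boundary. Let $\psi$ be a projective morphism from $M$ to an affine variety, with $L$ relatively ample. If some fiber has positive dimension, then $\psi$ is constant.*

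*Proof.* Take a smooth compact curve $C$ mapping nontrivially to a fiber. On the quadric bundle of null lines over $C$, the class $\mathcal O(1)$ has top self-intersection $-(n-1)\deg L|_C<0$. So after covering $C$, there is a null line subbundle $\ell\subset T|_C$ of positive degree.

The projective structures on the null geodesics tangent to $\ell$ define a $\mathbb P^1$-bundle $P\to C$. It has a section $C_0$ with normal bundle $\ell$, and a neighborhood of $C_0$ maps to $M$. Holomorphic functions near $C_0$ are constant, so the image lies in a fiber of $\psi$.

Transport a meromorphic frame of $\mathcal A|_C$ along the geodesics. This lifts the map meromorphically to the frame bundle of $\mathcal A$, which is a quasi-projective manifold. Since $P\setminus C_0$ is 1-convex, the lift extends to a rational map on $P$. The horizontal curves along which it leaves the frame bundle are disjoint from $C_0$. So they have negative self-intersection, and there is at most one, a section.

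A general fiber of $P$ therefore gives a nonconstant map to $M$ from a rational curve $C'$ with at most one orbifold point. As $C'$ is simply connected, $\mathcal A|_{C'}$ is trivial. Hence $T|_{C'}$ is globally generated and $H^1(C',T)=0$, so $C'$ deforms to pass through a general point.

Suppose that $\psi$ is not constant. Then some function on the base has a differential $\alpha$ which is nonzero along such a curve $C'$. Apply (2) to $\alpha$, using local frames of $L$. The class $c\in H^1(C',\Omega|_{C'})$ of the cocycle $\Upsilon$ satisfies
$$c\otimes\alpha+\alpha\otimes c-g^{-1}(c,\alpha)\,g=0.$$
Taking the trace gives $(2-n)g^{-1}(c,\alpha)=0$, so the last term vanishes. Contract with a section $\xi$ of $T|_{C'}$ such that $\alpha(\xi)=1$. Since $H^1(C',\mathcal O)=0$, we get $c=0$. This contradicts $\deg L|_{C'}>0$. ∎

*Proof of Theorem 4.1 when all $\delta_i$ vanish.* Multiples of the $D_i$ are then divisors of functions $u_i$ on $Y$, and $\Phi\subset Z=\bigcap D_i$. Let $M\to Z$ be the product of the punctured normal bundles of the $D_i$; for $k=0$ this is $X$. Its tangent bundle is the pullback of $T|_Z$, so $M$ has a conformal structure. The $u_i$ induce functions on $M$, and Lemma 4.2 applies to $(\varphi,u):M\to Y\times(\mathbb C^*)^k$. Hence $k=0$ and $Y$ is a point. So $D=0$, and $X$ is a Fano orbifold of Picard number one.

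Every torsion-free quotient of $T$ has positive degree. Otherwise some $\Omega^j$, $j\geq1$, contains a nef line bundle. If that bundle is ample, this contradicts Akizuki–Nakano vanishing or the negativity of $K_X$. If it is numerically trivial, it is torsion, and this contradicts $H^j(\mathcal O)=0$ on an étale cover.

By slopes, the second fundamental form of the maximal destabilizing subsheaf of $\mathcal A$ vanishes. That subsheaf therefore has degree zero, so $\mathcal A$ is semistable. By slopes again, the curvature $\Lambda^2T\to\operatorname{End}\mathcal A$ vanishes, and $g$ is flat. Fano orbifolds have finite fundamental group [Br]. So the developing map is a covering of $Q_n$, and hence an isomorphism. ∎

### The cone over the contraction

From now on assume $\delta_1\ne0$. For a $\varphi$-ample orbifold line bundle $A$, put
$$R=\bigoplus_{\nu\in\mathbb Z}H^0(X,A^\nu),\qquad\hat Y=\operatorname{Spec}R.$$
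This ring is finitely generated by the existence of flips [BCHM]. Let $\varepsilon$ generate the $\mathbb C^*$-action, so that $R_\nu$ has weight $\nu$. Let $V$ be the zero set of $R_{>0}$, and let $o\in V$ be the fixed point over $y$.

Then $\hat X=\hat Y\setminus V$ is the $\mathbb C^*$-bundle associated with $A$, and $V$ has codimension at least two. Hats denote preimages in $\hat X$; for the boundary we take the closure in $\hat Y$. Functions of negative weight vanish on $\hat\Phi$. There are homogeneous functions $u_i$ whose divisors are multiples of the $\hat D_i$. We identify the pullback $\mathcal T$ of $T$ with the kernel of $d\log u_1$ in the logarithmic tangent bundle of $\hat X$. Up to roots of unity, $g$ is a metric on $\mathcal T$ of some weight $l>0$.

**4.3. Proposition.** *For a suitable $A$, the germ of $(\hat Y,\hat D)$ at $o$ is the quotient of an snc pair by a finite group acting freely in codimension one.*

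*Proof of Theorem 4.1 from Proposition 4.3.* Suppose that $\varphi$ is birational. Then $X^+$ is the quotient by $\mathbb C^*$ of the complement of the zero set of $R_{<0}$. The action there has finite stabilizers and is free in codimension one. Every orbit over $y$ has $o$ in its closure. So slices transverse to $\varepsilon$ give orbifold charts for $(X^+,D^+)$. By Hartogs' theorem, $g$ and $g^{-1}$ extend to these charts.

If $\varphi$ is not birational, then $R_{<0}=0$. Linearize $\varepsilon$, the finite group and the boundary in the chart at $o$. All weights are nonnegative, and a boundary coordinate has positive weight. This gives the local product in Theorem B(2).

The metric extends to the origin, where it pairs the weights $w$ and $l-w$ of $\mathcal T$. So at least $n/2$ of these weights are positive. The nonzero weights of $\mathcal T$ are those of non-boundary coordinates, which gives $r\geq n/2$. ∎

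### Several boundary components

*Proof of Proposition 4.3 for $k\geq2$.* Take $A=L$. A linear combination $\alpha$ of $d\log u_1$ and $d\log u_2$ descends to $X$ and has nonzero residue along $D_2$. Then $\xi=\alpha^\sharp$ is a section of $\mathcal T$ of weight $-1$. It extends to a vector field on $\hat Y$ tangent to $\hat D$.

The set $W=(\hat\Phi\cap\hat D_2)\cup\{o\}$ is cut out by $\mathfrak m_y$, $R_{<0}$ and $u_2$. So it is invariant under $\xi$, which acts locally nilpotently on its coordinate ring.

As an ordinary vector field, $\xi$ has no zero on $W\setminus\{o\}$. At such a zero, $\xi$ would be a combination of the fields $z_i\partial_{z_i}$. The coefficients are multiples of $d\log u_i(\xi)$, which have weight $-1$ and hence vanish on $\hat\Phi$. But $\alpha$ is nowhere zero along $D_2$.

Suppose that $\xi$ fixes $o$. Let $\gamma(t)$ be another orbit in $W$, and let $a>0$ be the maximum of $\deg(f\circ\gamma)/\nu$ over generators $f\in R_\nu$, $\nu>0$. The function $\xi^\nu f$ has weight zero and vanishes at $o$, hence on $W$. So $a<1$.

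The limit $p=\lim_{t\to+\infty}t^{-a}\cdot\gamma(t)$ lies in $W\setminus\{o\}$. Since $\deg(f\circ\gamma)'\le a\nu-1<a(\nu-1)$, we have $(\xi f)(p)=0$ for all $f$. This is a contradiction.

Thus the flow of $\xi$ moves $o$ into $\hat X$, where the assertion holds. ∎

### One boundary component

*Proof of Proposition 4.3 for $k=1$.* Write $Z=D_1$, and take $A=\mathcal O(\pm Z)$. The equation of $Z$ is a function $z$ of weight $\pm1$. It is a submersion on $\hat X$ with relative tangent bundle $\mathcal T$. So the fibers of $z$ carry metrics and geodesics. The set $\Phi_Z=\Phi\cap Z$ is connected, because $R^1\varphi_*\mathcal O(-Z)=0$.

*Step 1. Entire geodesics.* Choose finitely many functions on the total space of $\mathcal T$, homogeneous for $\mathbb C^*$ and along the fibers. Choose them to include generators of $R$ and to embed this space as a closed subset of some $\hat X\times\mathbb C^M$. We call them coordinates. A geodesic continues as long as its coordinates stay bounded and it stays away from $V$.

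Let $C$ be a smooth curve mapping onto a given curve in $\Phi$. Since $\deg T|_C>0$, we may assume that $T|_C$ has a line subbundle $\ell$ of positive degree. Consider the geodesics with initial velocity in $\ell$. The $j$-th Taylor coefficient of a coordinate of weight $\nu$ and fiber degree $d$ is a section of $A^\nu\otimes\ell^{-d-j}$ on $C$. Thus all coordinates are polynomials in the parameter $t$, and those in $R_{\le0}$ are constant.

The points of $\ell$ where these polynomial curves meet $V$ form an algebraic set disjoint from the zero section. This set is finite, as $\deg\ell>0$. So over a general point of $C$ there is a nonconstant entire geodesic $\gamma:\mathbb C\to\hat\Phi$.

Near infinity we can write
$$\gamma(t)=t^a\cdot p(t^{-1/m}),\qquad a>0,\tag{3}$$
with $p$ holomorphic at $0$. Since $z\circ\gamma$ is constant, $p(0)\in\hat\Phi_Z$. As $c\to+\infty$, the entire geodesics $\gamma_c(t)=c^{-a}\cdot\gamma(ct)$ converge on $\mathbb C^*$ to the geodesic $\gamma_\infty(t)=t^a\cdot p(0)$. The latter reaches $o$ at $t=0$.

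*Step 2. An étale chart near the vertex.* Let $\mathcal N$ be a small ball around $v_0=\dot\gamma_\infty(1)$ in a chart of the total space of $\mathcal T$. For $v\in\mathcal N$, the geodesic $\gamma_v$ with $\dot\gamma_v(1)=v$ continues along the unit circle. For $v$ in a nonempty open set, namely near some $\dot\gamma_c(1)$, it exists on the closed unit disc $\bar\Delta$.

By the identity theorem and Hartogs' theorem, all coordinates extend to $\mathcal N\times\Delta$. In particular we get $\Psi:\mathcal N\times\Delta\to\hat Y$. The set $B=\Psi^{-1}(V)$ is finite over $\mathcal N$ and does not dominate it. So $B$ has codimension at least two, and off $B$ the map $\Psi$ is the geodesic flow.

Trivialize $\Psi^*\mathcal T$ by parallel transport in $t$. This is single-valued, because a general disc misses $B$. The Jacobi equation has coefficients holomorphic off $B$, hence everywhere. Varying $v$ with $z$ fixed gives arbitrary initial data at $t=1$, and therefore at $t=0$. So the relative differential of $\Psi$ is surjective at $(v_0,0)$. It does not kill $\partial_t$, whose image is parallel.

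Let $S$ be a general linear subspace of dimension $n+1$ containing the $t$-axis, regarded as a germ at $0=(v_0,0)$. Then $z$ is a submersion on $S$, the set $B\cap S$ has codimension at least two, and $\Psi:S\setminus B\to\hat X$ is étale. The relative metric, its inverse and $\varepsilon$ extend to $S$.

On the $t$-axis we have $\varepsilon=(t/a)\partial_t$, so $\varepsilon(0)=0$. The flow of $\varepsilon$ near $0$ is periodic. Indeed, for a suitable imaginary time it covers the identity of $\hat Y$ and fixes the axis, along which $\Psi$ is étale.

So there are coordinates $z,x_1,\dots,x_n$ on $S$ which are homogeneous for $\varepsilon$, with $x_j$ of rational weight $w_j$. Group them as $x_+,x_0,x_-$ by sign. The metric pairs $w$ with $l-w$, so the number $r$ of positive $w_j$ satisfies $r\geq n/2$. In particular $r\ge2$. Put $S_0=S\cap\{z=0\}$.

It remains to show that $\Psi^{-1}(o)$ is finite. Then $\Psi$ is finite and étale in codimension one, and it is Galois since $S\setminus B$ is simply connected.

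*Step 3. Decomposing $\varepsilon$.* On $\hat Z$, the endomorphism $\mu=\nabla\varepsilon$ is invariant. Its characteristic polynomial descends to $Z$ and is constant on $\Phi_Z$. Evaluating at $0\in S_0$ shows that the eigenvalues there are the $w_j$. Near $\Phi_Z$ we obtain spectral decompositions
$$\mathcal T=\mathcal T_+\oplus\mathcal T_0\oplus\mathcal T_-,\qquad\varepsilon=\varepsilon_++\varepsilon_0+\varepsilon_-.$$
We give each summand the projected connection. These data extend wherever the metric extends, in particular to $S_0$. We need two facts.

(i) *The zero set of $\varepsilon_\pm$ is smooth of codimension $\operatorname{rk}\mathcal T_\pm$, also in such extensions.* The determinant of $\nabla\varepsilon_\pm:\mathcal T_\pm\to\mathcal T_\pm$ is an invariant function. Its value on $\Phi_Z$ equals its value at $0\in S_0$, which is a product of nonzero $w_j$. So it is bounded away from zero near $\Phi_Z$.

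(ii) *Consider an arc $s^\alpha\cdot p(s)$ in $\hat Z$, with $p$ holomorphic at $s=0$ and $p(0)$ over a point near $\Phi_Z$. If $\pm\alpha>0$, the coordinates of $\varepsilon_\pm$ in a parallel frame tend to zero as $s\to0$.* For an invariant field $\eta$ we have $\nabla_\varepsilon\eta=\mu(\eta)$. So in an invariant frame, the connection along the arc has a simple pole with residue $\alpha\mu$. On $\mathcal T_\pm$ its eigenvalues have positive real part. Hence a bounded section has parallel coordinates $O(|s|^\beta)$ for some $\beta>0$.

By properness of $\varphi$, an arc in $\hat Z$ tending to a point of $V$ near $o$ has the form in (ii) with $\alpha>0$, after a base change. So $\varepsilon_+$ vanishes on $B\cap S_0$. This set contains $\{x_+=0\}$, and (i) gives
$$B\cap S_0=\{x_+=0\}.$$

*Step 4. The fiber in $Z$.* Extend $\Psi$ equivariantly. It induces an étale map from the orbifold $(S_0\setminus\{x_+=0\})/\mathbb C^*$ to $Z$. The compact weighted projective space $P=\{x_0=x_-=0\}$, of dimension $r-1\geq1$, maps into $\Phi_Z$.

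By Step 1, entire geodesics pass through a dense subset of $\hat\Phi_Z$. By (3), (ii) and Liouville's theorem, $\varepsilon_-$ vanishes along them. So $\varepsilon_-=0$ on $\hat\Phi_Z$. By weights and (i), the zero set of $\varepsilon_-$ in $S_0$ is $\{x_-=0\}$. On this set, invariant functions and invariant sections of $\mathcal T_0$ depend only on $x_0$. In particular $\varepsilon_0=0$ there.

Let $\Phi'$ be a component of $\Phi_Z$ meeting the image of $P$. We have shown that $\varepsilon$ is a nowhere vanishing section of $\mathcal T_+$ over $\Phi'$. The invariant connection shows that the Atiyah class of $\mathcal T_+$ there is $\mu$ times that of $A$. Hence, on a resolution of $\Phi'$,
$$0=c_r(\mathcal T_+)=\pm\Big(\prod_{w_j>0}w_j\Big)\,c_1(A)^r.$$
As $A$ is ample on $\Phi'$, we get $\dim\Phi'\le r-1$.

Near $P$, the preimage of $\Phi_Z$ is a union of sets $\{x_-=0,\ x_0=\text{const}\}$, each of dimension $r-1$. So this preimage is $P$. Since $\Phi_Z$ is connected, a neighborhood of $P$ is a finite étale cover of a neighborhood of $\Phi_Z$ in $Z$. Consequently, a power of each $x_j$ satisfies a monic equation whose coefficients are homogeneous holomorphic functions on $\hat Z$ over that neighborhood.

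*Step 5. Finiteness.* The pair $(\hat Y,\hat D)$ is plt. This is clear on $\hat X$. A divisor centered in $V$ is centered on the zero section of $A^{-1}$. A generating logarithmic volume form has weight $nl/2>0$, so such a divisor has positive log discrepancy.

Therefore the Cartier divisor $\hat D=\{z=0\}$ is normal [KM, 5.51]. Suppose that $V$ contains a divisor of $\hat D$ through $o$. At its general point $\hat Y$ is smooth, $z$ is a submersion, and the relative metric extends by Hartogs' theorem. By (ii), $\varepsilon_+$ vanishes along this divisor. That contradicts (i), as $r\geq2$.

So $V$ has codimension at least two in $\hat D$ near $o$, and the coefficients from Step 4 extend to $o$. The monic equations show that $\Psi^{-1}(o)\subset S_0$ is finite. ∎

## 5. Quotients of the Lie ball

The argument in this section follows Simpson's method [Si1]; see [Dg] for its logarithmic form.

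**5.1. Proposition.** *Let $(X,D)$ be an orbifold pair with a logarithmic conformal structure, and let $K_X+D$ be semiample and big. Then $U=\Gamma\backslash\mathbb D_n$ for a lattice $\Gamma$.*

*Proof.* Choose a generically finite map $\pi$ from a projective manifold $X'$ to the orbifold $X$, such that $D'=\pi^{-1}D$ is snc and $\pi^*L=\lambda^{-2}$. Put
$$E=\lambda\oplus W\oplus\lambda^{-1},\qquad W=\pi^*T\otimes\lambda.$$
The formulas $\theta_\xi(\sigma)=\xi\otimes\sigma$ on $\lambda$ and $\theta_\xi(w)=-g(\xi,w)$ on $W$ define a logarithmic Higgs field. It is skew for the natural quadratic form on $E$. By Corollary 2.2, $c_1(E)=\mathrm{ch}_2(E)=0$.

The logarithmic tangent sheaf of a minimal log canonical pair of log general type is semistable with respect to $K_X+D$ [GT, Theorem C]. So $W$ is $\lambda$-semistable of degree zero. Stability of $E$ can be tested on graded Higgs subsheaves. A nonzero one of smaller rank has no component in $\lambda$ and a nonzero component in $\lambda^{-1}$. Its degree is thus at most $-\lambda^n<0$.

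For $H$ ample, the degrees of subsheaves against the classes $\lambda^jH^{n-1-j}$ are bounded above. Hence $E$ is also stable for the ample class $\lambda+\epsilon H$, with $\epsilon>0$ small.

A stable logarithmic Higgs bundle with $c_1=\mathrm{ch}_2=0$ has a pluriharmonic metric on $U'=X'\setminus D'$, unique up to scale and adapted to the trivial parabolic structure [Mo, Theorem 9.4]. Adaptedness means that local sections of $E$ have norm $O(\prod|z_j|^{-\epsilon})$ for every $\epsilon>0$. By uniqueness, the metric respects the grading and the quadratic form. So it defines a real variation of Hodge structure of type $(1,n,1)$. The local monodromies are unipotent [Si2].

The period map takes values in $\mathbb D_n$. Its differential is $d\pi$ followed by a conformal isomorphism of $\pi^*T$ with the pulled-back tangent bundle of $\mathbb D_n$. Hence $g$ is flat, and its developing map takes values in $\mathbb D_n$. The invariant metric of $\mathbb D_n$ pulls back to the finite étale cover $U_1$ of $U$ that corresponds to the image of $\pi_1(U')$. We show that this metric is complete.

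The bundle $\pi^*\Omega=\lambda\wedge W$ is the top Hodge bundle of $\Lambda^2E$, a variation with three Hodge pieces. So the norm of a local section $\sigma$ is given by the flat Hermitian form. Let $N_j$ be the logarithms of the local monodromies. By adaptedness and the norm estimates of [CKS],
$$\sigma=\exp\Big(\sum\frac{\log z_j}{2\pi i}N_j\Big)\,\sigma_0(z)$$
with $\sigma_0$ holomorphic. Every linear combination of the $N_j$ has cube zero on $\Lambda^2E$. Therefore $|\sigma|^2=O\big((\sum\log|z_j|)^2\big)$.

Let $s_D$ define $D$, and put $\rho=-\log\|s_D\|^2\ge2$ for a suitable smooth metric. Then $\partial\rho$ is a smooth section of $\Omega$, so $|\partial\rho|=O(\rho)$. Thus $\log\rho$ is a proper Lipschitz function on $U_1$, and the metric is complete.

The developing map is therefore a covering of $\mathbb D_n$, hence an isomorphism. The volume is finite by the Schwarz lemma. ∎

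## 6. Torus fibrations

**6.1. Proposition.** *Let $(X,D)$ be an orbifold pair with a logarithmic conformal structure. Assume that $K_X+D$ is semiample and $0<\kappa<n$. Then $\kappa=1$, the universal cover of $U$ is conformally $\mathbb D_1$, and $U$ is as in Theorem A(2).*

Let $f:X\to Y$ be the Iitaka fibration and $F$ a general fiber. By Proposition 2.1, $T|_F$ has a holomorphic connection. It is an extension of a trivial bundle by the logarithmic tangent bundle of $F$. So Lemma 3.1 applies to $F$.

Spread this out from the geometric generic fiber. We get a generically finite cover $\tilde X\to X$ which, over an open part of a new base, is a family of toric bundles over abelian varieties.

### A conformal vector field

**6.2. Lemma.** *After a further base change, a nontrivial connected group $G$ acts generically freely on this family, along the fibers. It preserves the conformal structure and all logarithmic pluricanonical forms coming from $X$. Either $G$ is the structure torus, or the fibers are abelian varieties isomorphic to $G$.*

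*Proof.* If the structure torus is nontrivial, take it as $G$. Otherwise $F$ is covered by an abelian variety $A$, on which we may assume $L$ trivial. The extension $0\to T_A\to T|_A\to\mathcal O^{\kappa}\to0$ is a bundle as in Lemma 3.2, and $N$ is the Kodaira–Spencer map.

Use $g$ and the polarization to regard $N$ as a tensor in $T_p^{\otimes3}$, whose factors are the argument, the value and $\gamma$. By Lemma 3.2 applied to $g$, it is skew in the first two factors. It is symmetric in the last two, because the family is polarized. Such a tensor is zero; this argument is from [JR2]. So the family becomes a product, and we take $G=A$.

In both cases $T$ has an invariant frame along the compact orbit closures. In this frame the conformal structure is a holomorphic map to the affine variety $PGL_n/PO_n$, so it is constant. Finally, the pluricanonical forms are products of forms from the base with powers of the invariant relative volume form. ∎

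**6.3. Lemma.** *We have $\kappa=1$ and $G=\mathbb C^*$. After an étale cover of degree at most two, the generator of $G$ is a nowhere vanishing section $v$ of $T$, with $v^\flat$ proportional to $df$.*

*Proof.* Regard $0\neq v\in\operatorname{Lie}G$ as a finitely multivalued conformal vector field on $X$. It is a parallel section of a holomorphic connection, so each branch extends across divisors in $U$.

It is also logarithmic along $D$. To see this, consider the divisorial valuations of $\tilde X$ along which some $s\in H^0(X,N(K_X+D))$ has a pole of order $N$. By semiampleness, these are exactly the valuations over log canonical places of $(X,D)$. They form a countable $G$-invariant set. On an equivariant model, the center of such a valuation has a countable orbit, so it is invariant under the connected group $G$. Blowing up centers repeatedly, we realize the valuation by an invariant divisor. Thus $v$ is tangent to every divisor over $D$.

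Hence $v$ is a global section of the pullback of $T$. By $(*)$, the form $s^{1/N}v^\flat$ is closed for all $s\in H^0(L^{-N})$. Therefore $d(s/s')\wedge v^\flat=0$ for all $s,s'$.

It follows that $Y$ is a curve and that $v^\flat$ is proportional to $df$. So $\dim G=1$. Since $\dim F\geq2$, we have $G=\mathbb C^*$. Normalize $v$ to be $\pm z\partial_z$ along the horizontal boundary. Then $v$ is well defined on $X$ up to sign, and $g(v,v)=0$.

Suppose that $v$ vanishes at $p$ as a section of $T$. After extracting square roots of the boundary coordinates, $v$ is single-valued near $p$. Its flow is periodic, so we can linearize it as $v=\sum w_jx_j\partial_j$, where only non-boundary coordinates occur.

The field $v$ preserves $g_s$ for some $s$ with $s(p)\neq0$. So $g_s(p)$ pairs the weight spaces $w$ and $-w$ perfectly. The quadratic term $\sum w_jw_k\,g_{jk}(p)x_jx_k$ of $g_s(v,v)$ is then nonzero, a contradiction. Thus $v$ has no zeros, and the double cover defined by $\pm v$ is étale. ∎

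### The period map

Pass to this cover and to the Stein factorization. Let $t$ be a coordinate at a point of $Y$, and let $s$ be nonzero along its fiber. The form $s^{1/N}v^\flat$ is closed, proportional to $dt$, and nowhere zero in $\Omega$. So it is a unit times $t^\beta dt/t$ for some $\beta\in\mathbb Q$.

A component of the fiber lying in $D$ forces $\beta=0$. A component of multiplicity $m$ not lying in $D$ forces $\beta=1/m$. So there are two possibilities. Either the whole fiber lies in $D$, in which case we call the point a cusp, or $t^{1/m}$ is a submersion on all strata.

Let $\Sigma$ be the set of cusps, and let $\mathcal C$ be $Y\setminus\Sigma$ with the orbifold multiplicities $m$. Then
$$L^{-1}\simeq f^*(K_{\mathcal C}+\Sigma).$$
This has positive degree on $Y$, so the universal cover of $\mathcal C$ is $\mathbb H$.

Over $\mathbb H$, our family is a proper submersion, differentiably trivial as a family of orbifold pairs. So the cover of $F$ given by Lemma 3.1 extends to an étale cover of the family, whose fibers are manifolds.

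On each fiber, $v$ generates a $\mathbb C^*$-action. Its fixed locus consists of the two boundary components, with normal weights $\pm1$. By the Białynicki-Birula decomposition, the complement is a principal $\mathbb C^*$-bundle over one of them. These components are projective and diffeomorphic to tori, so they are abelian varieties of dimension $d=n-2$. Let $\Pi$ be their period map, from $\mathbb H$ to Siegel space.

The next lemma is an instance of the Arakelov equality [VZ].

**6.4. Lemma.** *Up to the action of $Sp_{2d}(\mathbb R)$, we have $\Pi(\tau)=\tau I_d$.*

*Proof.* On the horizontal boundary, the relative logarithmic tangent bundle is $v^\perp/v$. It carries a nondegenerate $L$-valued quadratic form. So the square of the relative log canonical bundle is $f^*(K_{\mathcal C}+\Sigma)^d$, including over the cusps.

Let $\omega_\tau$ be the relative $d$-form whose square corresponds to $d\tau^d$. The function
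$$\psi=\|\omega_\tau\|^2_{L^2}\big/(\operatorname{Im}\tau)^d$$
descends to $\mathcal C$. Near a cusp, $f$ is monomial in the boundary coordinates. The $L^2$-norm of a generating relative logarithmic form therefore lies between a positive constant and a power of $|\log|t||$. Hence $\log\psi=O(\log|\log|t||)$.

Up to a harmonic function, $\log\psi$ equals $\log\det\operatorname{Im}\Pi-d\log\operatorname{Im}\tau$. Let $\sigma_j$ be the singular values of $(\operatorname{Im}\tau)(\operatorname{Im}\Pi)^{-1/2}\,\Pi'\,(\operatorname{Im}\Pi)^{-1/2}$. Then
$$\partial_\tau\partial_{\bar\tau}\log\psi=\frac{d-\sum\sigma_j^2}{4(\operatorname{Im}\tau)^2}.$$
The Schwarz lemma gives $\sigma_j\le1$. So $\log\psi$ is subharmonic, and by its growth it is constant. Thus all $\sigma_j=1$. The equality case of the Schwarz lemma, in the bounded realization, gives the assertion. ∎

*Proof of Proposition 6.1.* The family of abelian varieties over $\mathbb H$ has a section. By Lemma 6.4, it is the quotient of $\mathbb H\times\mathbb C^d$ by $z\mapsto z+a\tau+b$, where $(a,b)$ runs through a lattice in $\mathbb R^{2d}$.

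The Chern class of the $\mathbb C^*$-bundle has type $(1,1)$ for every $\tau$. So it has the form $q(a,b')-q(a',b)$ with $q$ symmetric. The universal cover of $U$ is therefore $\mathbb H\times\mathbb C^d\times\mathbb C$, and the fundamental group of the fiber acts as in (1). The constant $c$ is now replaced by a function of $\tau$, whose derivative $\chi_{a,b}(\tau)$ is linear in $(a,b)$. This term accounts for a twist by a bundle of Chern class zero.

Scale $g$ so that $\partial_w^\flat=d\tau$. Then $g$ is invariant under these transformations, and
$$g=2\,d\tau\,dw-p(dz,dz)+2\beta(dz)\,d\tau+\phi\,d\tau^2,$$
with coefficients independent of $w$. Invariance first gives $p=p(\tau)$, and then
$$\beta(z+a\tau+b)-\beta(z)=(p-q)(a,\cdot).$$
So $\beta$ is affine in $z$, and the identity extends to all real $(a,b)$. Taking $a=0$ gives $\beta=\beta(\tau)$. Hence $p=q$, and $q$ is nondegenerate. The $d\tau^2$-term now gives
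$$\phi(z+a\tau+b)-\phi(z)=-2\beta(a)-2\chi_{a,b}.$$
Thus $\phi$ is affine in $z$.

Adding $\beta(\tau)(z)$ to $w$ removes the mixed term. A translation $z\mapsto z+\sigma(\tau)$, followed by the same kind of change of $w$, alters the linear part of $\phi$ by a nonzero constant times $q(\sigma'',\cdot)$. So that part can be removed as well. Adding a function of $\tau$ to $w$ removes the rest of $\phi$. All these changes are global over $\mathbb H$, and they give $g=g_0$ on $\mathbb D_1$. ∎

## 7. Classification

*Proof of Theorems A and B.* Run the $(K_X+D)$-minimal model program with scaling of an ample divisor. By Theorem 4.1, every pair that occurs is an orbifold pair with a logarithmic conformal structure.

If $K_X+D$ is not pseudoeffective, the program ends with a Mori fiber space [BCHM]. Theorem 4.1 then gives the conclusion of Theorem B.

Otherwise a good minimal model exists ([OA], [HJL]). By [Bi], the program terminates with a pair $(X',D')$ such that $K_{X'}+D'$ is semiample. In particular $\kappa\geq0$. Propositions 3.3, 5.1 and 6.1 show that $\kappa\in\{0,1,n\}$ and that
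$$U'=X'\setminus D'=\Gamma\backslash\mathbb D_\kappa,$$
with the stated properties. If $K_X+D$ is nef, then $X=X'$ and we are done.

In general, $U$ and $U'$ share a dense Zariski open set. So $g$ is flat on $U$, its holonomy lies in $\Gamma$, and its developing map sends a dense set into $\mathbb D_\kappa$. This map is open. For $\kappa=1$ or $n$, its image therefore lies in $\mathbb D_\kappa$.

For $\kappa=0$, a power of the constant volume form on $\mathbb C^n$ generates $H^0(X',N(K_{X'}+D'))=H^0(X,N(K_X+D))$. It is holomorphic on $U$ and has a pole along $Q_n\setminus\mathbb C^n$. So again the image lies in $\mathbb D_0$.

We obtain an étale birational morphism $U\to U'$. It is an open embedding by Zariski's main theorem. The program extracts no divisors, so the complement has codimension at least two. ∎

**7.1. Corollary.** *A projective manifold of dimension $n\geq3$ with a holomorphic conformal structure is $Q_n$, a finite étale quotient of an abelian variety, or a quotient of the Lie ball. The structure is flat.*

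*Proof.* Take $D=0$. If $K_X$ is not nef, the first case of Section 4 shows that $Q_n$ is an étale cover of $X$. The cover is trivial, since $\chi(\mathcal O_{Q_n})=1$. If $K_X$ is nef, apply Theorem A and note that $\kappa=1$ requires a boundary. ∎
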